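\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\mc}{\mathcal}
\nc{\bs}{\boldsymbol}
\nc{\g}{{\mathfrak g}}
\nc{\gt}{{\mathfrak g}^t}
\nc{\h}{{\mathfrak h}}
\nc{\n}{{\mathfrak n}}
\nc{\bb}{{\mathfrak b}}
\nc{\mm}{{\mathfrak m}}
\nc{\pp}{{\mathfrak p}}
\nc{\W}{{\mathcal W}}
\nc{\A}{{\mathcal A}}
\nc{\B}{{\mathcal B}}
\nc{\D}{{\mathcal D}}
\nc{\N}{{\mathcal N}}
\nc{\K}{{\mathcal K}}
\nc{\E}{{\mathcal E}}
\nc{\PP}{{\mathbb P}}
\nc{\al}{\alpha}
\nc{\ga}{\gamma}
\nc{\la}{\lambda}
\nc{\La}{\Lambda}
\nc{\ka}{\kappa}
\nc{\om}{\omega}
\nc{\pa}{\partial}
\nc{\ph}{\varphi}
\nc{\Op}{\on{Op}}
\nc{\Ver}{\on{Ver}}
\nc{\len}{\on{length}}

\begin{document}

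\title[Populations and the Verlinde formula]
{Populations of critical points, dormant opers, and the Verlinde formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count populations of critical points of master functions in characteristic $p$, for every simple Lie algebra with Coxeter number $h<p$. Their number, with multiplicities, is a fusion coefficient.

Populations correspond to dormant opers on the projective line. We prove more generally that the number of dormant $G$-opers on any pointed stable curve is given by the Verlinde formula of the Langlands dual root system. This extends Joshi's conjecture, proved by Wakabayashi for $PGL_n$ and large $p$, to all adjoint simple groups, all residues, and all $p>h$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be a complex simple Lie algebra with simple roots $\al_1,\dots,\al_r$, weight lattice $P$, root lattice $Q$, Weyl group $\W$ and Coxeter number $h$. Dominant weights $\La_1,\dots,\La_n$, distinct points $z_1,\dots,z_n$ of a line, and non-negative integers $l_1,\dots,l_r$ determine the master function \eqref{master}. Its critical point equations are the Bethe ansatz equations of the Gaudin model. The weight $\sum\La_s-\sum l_i\al_i$ is called the weight at infinity.

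Mukhin and Varchenko \cite{MV1} found that complex critical points come in families, which they called populations. They conjectured that a population is the flag variety of the Langlands dual algebra, and that the number of populations is a tensor product multiplicity. For simple $\g$ both statements are now known. See \cite{MV2,Fr} for the first, and \cite{MTV,FFR,Ry} for the second, in the language of differential operators and opers.

In this paper the ground field $k$ is algebraically closed of characteristic $p>h$. The constants of integration are then the rational functions of $x^p$, and the Weyl group gives way to the affine Weyl group $\W_p=\W\ltimes pQ$. Write $w\cdot\La=w(\La+\rho)-\rho$ for its shifted action, and let
\[
\A=\{\La\in P\ |\ 0<\langle\La+\rho,\al^\vee\rangle<p\ \text{ for all positive roots }\al\}
\]
be the fundamental alcove. Let $L_\La$ be the irreducible $\g$-module with highest weight $\La$, and $\chi_\La$ its character. Let $G$ be the adjoint group over $k$ whose root system is dual to that of $\g$.

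\begin{theorem}\label{th pop}
Let $n\ge2$, let $\La_1,\dots,\La_n\in\A$, and let $z_1,\dots,z_n\in k$ be distinct.
\begin{enumerate}
\item[$\bullet$] Every population is in bijection with the set of $k(x^p)$-points of the flag variety of $G$.
\item[$\bullet$] The weights at infinity of the members of a population lie in one orbit $\W_p\cdot\La_\infty$, where $\La_\infty\in\A$ and $\sum\La_s-\La_\infty\in Q$.
\item[$\bullet$] For every such $\La_\infty$, the corresponding populations are the points of a finite scheme, the scheme of Theorem \ref{bijection}, whose length is
\begin{equation}\label{fusion}
\sum_{w\in\W_p,\ w\cdot\La_\infty\ \mathrm{dominant}}\det(w)\
[\,L_{\La_1}\otimes\dots\otimes L_{\La_n}:L_{w\cdot\La_\infty}\,].
\end{equation}
\item[$\bullet$] Every critical point with weight at infinity in $\A$ belongs to a population.
\end{enumerate}
\end{theorem}

The number \eqref{fusion} is the fusion coefficient of modular representation theory \cite{GM,AP}. If $\sum\La_s\in\A$, it is the multiplicity predicted in \cite{MV1}.

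We deduce Theorem \ref{th pop} from a result on curves of any genus. An oper is called \emph{dormant} if its $p$-curvature is zero. Such opers arose in Mochizuki's $p$-adic Teichm\"uller theory \cite{Mo}, and in type $A$ they describe the stable bundles which are most destabilized by Frobenius \cite{JP}. Let $\Gamma=\on{Hom}(P/pP,\mathbb C^\times)$. This is the $p$-torsion of a maximal torus of the simply connected group of $\g$. Let $\Gamma^{\rm reg}$ be its set of regular elements.

\begin{theorem}\label{th main}
Let $X$ be a stable curve of genus $g$ over $k$ with $n\ge0$ marked points. Let $\La_1,\dots,\La_n\in\A$ have their sum in $Q$. Then the scheme of dormant $G$-opers on $X$ with these weights at the marked points is finite, of length
\begin{equation}\label{verlinde}
\Ver_g(\La_1,\dots,\La_n)=\sum_{\zeta\in\Gamma^{\rm reg}/\W}
\Big(\frac{p^r}{\prod_{\al}(1-e^\al(\zeta))}\Big)^{g-1}\ \prod_{s=1}^n\chi_{\La_s}(\zeta),
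\end{equation}
where $\al$ runs over all roots of $\g$.
\end{theorem}

Every dormant oper has weights of this kind, so the theorem counts all of them. The count is with multiplicities; we do not claim that the scheme is reduced. For simply laced $\g$, the number \eqref{verlinde} is $|P/Q|^{-g}$ times the dimension of the space of conformal blocks of level $p-h$.

For $\g=sl_2$ and $n=0$ the formula reads
\[
\frac{p^{g-1}}{2^{2g-1}}\ \sum_{j=1}^{p-1}\Big(\sin\frac{\pi j}{p}\Big)^{2-2g}.
\]
This was proved in \cite{Mo} for $g=2$ and in \cite{W1} for all $g$. For $sl_2$ with marked points see \cite{Mo,Os}. In type $A$ with $n=0$, formula \eqref{verlinde} was conjectured by Joshi \cite{J}. Wakabayashi \cite{W2} proved it for $p$ large compared with the rank and the genus, using Quot schemes and the Vafa--Intriligator formula. He also showed that for general $G$ the counts form a two-dimensional topological field theory \cite{W2,W3}. We are not aware of an earlier general formula for any other series of groups, or for arbitrary weights in rank above one. As an example, Theorem \ref{th main} says that a curve of genus two in characteristic $13$ has $299$ dormant $G_2$-opers.

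In Section \ref{sec pop} we define populations in characteristic $p$. Section \ref{sec op} contains the local theory of opers. In Section \ref{sec bij} we identify populations with dormant opers on the line, adapting the Miura opers of \cite{MV2,Fr}. Bethe ansatz equations modulo $p$ were studied earlier in \cite{V,W4}.

In Section \ref{sec fam} we reduce Theorem \ref{th main} to the line with three marked points. This reduction is due to Mochizuki and Wakabayashi. We include proofs, since we need it for lengths and for all $p>h$.

In Section \ref{sec two} we study connections on the line with two poles. We write the locus of dormant connections as an alternating sum of cycles indexed by $\W_p$. This is the first main step. It is modeled on the description of characteristic cycles of Schubert cells as limits of twisted conormal bundles, cf. \cite{Gi}.

In Section \ref{sec three} we intersect that sum with a family of opers whose residues at two points are free. This is the second main step. It shows that fusion with a weight $\La$ is multiplication by some $\W$-invariant function on $\Gamma$. Fusion with the zero weight then forces that function to be $\chi_\La$.

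The Appendix contains the identities for characters which we use.

\section{Master functions and populations}\label{sec pop}

\subsection{The alcove}
We denote coroots of $\g$ by $\ga$ and regard them as linear functions on $P$. Set $\ga_i=\al_i^\vee$ and $\ga_0=p-\ga_{\max}$, where $\ga_{\max}$ is the highest coroot. The group $\W_p$ is generated by the reflections $s_0,\dots,s_r$ in the hyperplanes $\ga_i=0$. We write $\det(w)$ for the determinant of the linear part of $w$. Let $N$ be the number of positive roots, and let $\La^*$ be the highest weight of $L_\La^*$.

An element of $P/pP$ is \emph{regular} if no coroot vanishes on it modulo $p$.

\begin{lem}\label{alcove}
The group $\W$ acts freely on the regular elements of $P/pP$. Fix a coset of $Q$ in $P$. Then every regular orbit contains $\La+\rho$ for exactly one $\La\in\A$ in this coset.
\end{lem}

\begin{proof}
Since $p>h$, the order of $P/Q$ is prime to $p$. Hence any coset of $Q$, taken modulo $pQ$, maps bijectively and $\W$-equivariantly to $P/pP$. The lemma follows because $\W_p$ acts simply transitively on alcoves.
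\end{proof}

\subsection{Critical points}
Normalize the scalar product so that short roots have square $2$. Take variables $t_1,\dots,t_l$ with colors $c(j)\in\{1,\dots,r\}$, the color $i$ occurring $l_i$ times. The \emph{master function} is
\begin{equation}\label{master}
\Phi=\prod_{j,s}(t_j-z_s)^{-(\La_s,\al_{c(j)})}\prod_{j<j'}(t_j-t_{j'})^{(\al_{c(j)},\al_{c(j')})}.
\end{equation}
A \emph{critical point} is a zero of $d\Phi$ in $k^l$ at which all $t_j,z_s$ are distinct. It is represented by the polynomials $y_i=\prod_{c(j)=i}(x-t_j)$. Set
\[
T_i=\prod_{s=1}^n(x-z_s)^{\ga_i(\La_s)},\qquad \ph_i=T_i\prod_{j=1}^r y_j^{-\ga_i(\al_j)}.
\]
The function $\ph_i$ has double poles at the roots of $y_i$. The critical point equations say that the residues at all these poles are zero.

\subsection{Reproduction procedure}
Let $K=k(x)$ and $C=k(x^p)$. A \emph{tuple} is an element $\bs y=(y_1,\dots,y_r)$ of $(K^\times/C^\times)^r$. Its functions $\ph_i$ are defined up to $C^\times$, and its weight at infinity $\sum\La_s-\sum(\deg y_i)\al_i$ is defined modulo $pQ$.

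If $\ph_i=F'$ with $F\in K$, then $(y_1,\dots,Fy_i,\dots,y_r)$ is called an \emph{immediate descendant} of $\bs y$ in the direction $i$. For $\tilde y_i=Fy_i$ this is the Wronskian equation of \cite{MV1},
\[
y_i\tilde y_i'-y_i'\tilde y_i=T_i\prod_{j\ne i}y_j^{-\ga_i(\al_j)}.
\]
The relation is symmetric, since $\ph_i/F^2=(-1/F)'$. The functions $F+c$, $c\in C$, give distinct descendants. A tuple is \emph{fertile} if it has immediate descendants in all directions. In characteristic $p$ this does not follow from the vanishing of residues, since $x^{p-1}$ has no antiderivative.

Two tuples are \emph{equivalent} if they are joined by a chain of immediate descendants. A \emph{population} is an equivalence class which consists of fertile tuples and contains a tuple representing a critical point.

\section{Opers in characteristic $p$}\label{sec op}

\subsection{The dual group}
Let $H\subset B=HU\subset G$ be a maximal torus and a Borel subgroup, and let $B_-$ be the opposite Borel subgroup. The cocharacter lattice of $H$ is $P$, and the roots of $G$ are the $\ga$. Let $\gt,\bb,\n$ and $\h=P\otimes k$ be the Lie algebras of $G,B,U,H$. Let $e_\ga$ be root vectors, and let $e_i,f_i$ be Chevalley generators with $[e_i,f_i]=\al_i$. The $\al_i$ form a basis of $\h$. We write $\exp(\eta e_i)$ for the elements of a root subgroup.

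We embed $\gt$ in $\on{End}(\gt)$ by the adjoint action. It is then closed under $p$-th powers, and the solutions of $M^p=M$ in $\h$ form $P/pP$. The \emph{class} $[M]$ of $M\in\gt$ is its image in $\gt/\!/G=\h/\W$.

Let $\gt=\bigoplus\gt_j$ be the grading by height and $f=\sum f_i$. The prime $p$ is very good for $G$, so the following facts hold \cite{Sp}, \cite[Section 3]{Ri}.
\begin{enumerate}
\item[(K1)] The map $\on{ad}f:\gt_j\to\gt_{j-1}$ is injective for $j\ge0$ and surjective for $j\le1$. The symmetric statement holds for $\sum e_i$.
\item[(K2)] If $V$ is a graded complement to $[f,\n]$ in $\bb$, then $M\mapsto[M]$ is an isomorphism $f+V\to\h/\W$.
\end{enumerate}
Fix $V$ and a basis $V_i\in\gt_{d_i-1}$ of it. We have $d_i\ge2$. By (K1), the centralizer in $\gt$ of an element of $f+\bb$ has dimension at most $r$.

\subsection{Opers and $p$-curvature}
Let $X\to S$ be a family of pointed stable curves over a $k$-scheme. Let $\om$ be the relative dualizing sheaf twisted by the marked points. Sections of $\om^{-1}$ are derivations, and all connections take values in $\om$. \'Etale locally $\om^{-1}$ has a generator $\pa$ with $\pa^p=\pa$. At a smooth point take $u\pa_u$, where the coordinate $u$ vanishes if the point is marked and is invertible otherwise. At a node $uv=\mathrm{const}$ take $u\pa_u-v\pa_v$.

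An \emph{oper} \cite{BD} is a $G$-bundle $E$ with a connection $\nabla$ and a reduction $E_B$ to $B$, such that for a local generator $\pa$ of $\om^{-1}$ and a local trivialization of $E_B$,
\[
\nabla_\pa=\pa+\sum_i\phi_if_i+v,\qquad \phi_i\ \text{invertible},\quad v\in\bb\otimes\mc O_X.
\]
The same definition applies on any smooth pointed curve and over the field $K$. By (K1) and induction on the height, a unique $B$-valued gauge transformation brings $\nabla_\pa$ to the \emph{canonical form} $\pa+f+\sum v_iV_i$. In particular opers have no automorphisms.

Replacing $\pa$ by $\phi\pa$ replaces $v_i$ by $\phi^{d_i}v_i$ plus an expression in $\phi$ and the $v_j$ with $d_j<d_i$. So the sheaf of opers is an iterated torsor under the sheaves $\om^{d_i}$. These have no $H^1$ on stable curves. Hence opers are parametrized by a tower of affine bundles $\Op(X/S)\to S$.

The \emph{$p$-curvature} $\psi(\pa)=\nabla_\pa^p-\nabla_{\pa^p}$ is a horizontal section of the adjoint bundle $\g_E$. A connection is \emph{dormant} if $\psi=0$. Dormant opers form a closed subscheme $\D(X/S)\subset\Op(X/S)$. We omit $S$ if $S=\on{Spec}k$. By Cartier's theorem \cite[Theorem 5.1]{Ka}, dormant connections without poles on a smooth curve are the same as bundles on its Frobenius twist.

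If $D=\nabla_\pa$ and $m$ is a section of $\g_E$ with coefficients in a $\pa$-stable ideal of square zero, then Jacobson's formula gives
\begin{equation}\label{jacobson}
(D+m)^p=D^p+(\on{ad}D)^{p-1}m.
\end{equation}

\subsection{Residues}

\begin{lem}\label{normal}
Let $(O,\mm)$ be a complete Noetherian local $k$-algebra with residue field $k$. Let $\pa$ be a derivation with $\pa^p=\pa$ and $\pa O\subset\mm$. If $D=\pa+M$, $M\in\gt\otimes O$, satisfies $D^p=D$, then $D$ is gauge equivalent to $\pa-\la$ with $\la\in P/pP$.
\end{lem}

\begin{proof}
Modulo $\mm$ we have $M^p=M$. So $M$ is semisimple there and conjugate to some $-\la\in P/pP$. Suppose that $M=-\la+m$ with $m\equiv0$ modulo $\mm^j$, $j\ge1$. By \eqref{jacobson} we have $m\equiv(\pa-\on{ad}\la)^{p-1}m$ modulo $\mm^{j+1}$. Thus $m$ lies in the image of $\pa-\on{ad}\la$ modulo $\mm^{j+1}$, and a gauge transformation congruent to $1$ modulo $\mm^j$ removes it. The product of these transformations converges.
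\end{proof}

The \emph{residue} of an oper at a marked point $u=0$ is the value of $\nabla_{u\pa_u}$ there. The oper has \emph{weight} $\La\in\A$ at this point if the class of the residue is $[-\La-\rho]$. Let $\D(X/S;\La_1,\dots,\La_n)$ be the scheme of dormant opers with given weights.

\begin{cor}\label{decomp}
For $S$ of finite type over $k$, the scheme $\D(X/S)$ is the disjoint union of the schemes $\D(X/S;\La_1,\dots,\La_n)$ with $\La_s\in\A\cap Q$.
\end{cor}

\begin{proof}
The residue $M$ of a dormant oper satisfies $M^p=M$. Lemma \ref{normal} with $\pa=0$ shows that over any complete local ring of $\D(X/S)$ at a closed point, $M$ is conjugate to a constant $-\la$. The element $\la$ is regular, since its centralizer has dimension at most $r$. Now apply Lemma \ref{alcove}.
\end{proof}

\subsection{Removable singularities}
The next lemma is known in characteristic zero \cite[Section 2.9]{FG}. The alcove condition makes the same argument work here.

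Let $u$ be a coordinate on a smooth affine curve which vanishes only at the marked point. Let $R$ be a $k$-algebra, and $O$ the ring of functions on the curve with coefficients in $R$. Let $\La\in\A$ and $\nu=\La+\rho$. Consider an operator
\begin{equation}\label{regular}
\pa_u+\sum_iu^{\ga_i(\La)}f_i+v,\qquad v\in\bb\otimes O.
\end{equation}
After multiplication by $u$ and the gauge transformation $u^\nu$, it becomes an oper of weight $\La$. We call such opers \emph{$\La$-regular}.

\begin{lem}\label{removable}
Being $\La$-regular is a closed condition on an oper. The form \eqref{regular} of a $\La$-regular oper is unique up to $U(O)$. Every dormant oper of weight $\La$ is $\La$-regular.
\end{lem}

\begin{proof}
By (K2), an oper of weight $\La$ can be written as $u\pa_u+f-\nu+uv$ with $v\in\bb\otimes O$. Call this form \emph{prepared} if, for each $\ga>0$, the coefficient of $e_\ga$ is divisible by $u^{\ga(\nu)}$.

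Let $U_j\subset U(O)$ be the subgroup of elements congruent to $1$ modulo $u^j$. An element $1+u^j\xi+\cdots$ of $U_j$, $j\ge1$, does not change the operator modulo $u^j$. It adds $[\nu,\xi]-j\xi-[f,\xi]$ to the coefficient of $u^j$. Restrict this linear map to the span of the $e_\ga$ with $\ga(\nu)>j$, and project back to this span. The result is triangular, with diagonal entries $0<\ga(\nu)-j<p$, so it is invertible. By induction on $j$, a prepared form exists.

The gauge transformation $u^{-\nu}$ takes the prepared forms to the operators
\begin{equation}\label{prepared}
u\Big(\pa_u+\sum_iu^{\ga_i(\La)}f_i+v\Big)+c,\qquad v\in\bb\otimes O,\quad c\in\n\otimes R.
\end{equation}
Hence the group $U^\nu=u^\nu U(O)u^{-\nu}$ preserves the set of prepared forms. Conversely, let $b\in U(O)$ take one prepared form to another. Then $b\in U_1$, because $U$ acts freely on $f+\bb$. Suppose that $b\in U_jU^\nu$. The components of $\xi$ with $\ga(\nu)\le j$ can be absorbed in $U^\nu$, and the others vanish by the invertibility above. So $b\in U_{j+1}U^\nu$. Since $U_p\subset U^\nu$, we get $b\in U^\nu$.

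Thus \eqref{prepared} is unique up to $U(O)$, the element $c$ is unique up to conjugation, and $\La$-regularity is the equation $c=0$. For a dormant oper $c^p=c$. As $c$ is nilpotent, $c=0$.
\end{proof}

\section{Populations and flag varieties}\label{sec bij}

\subsection{The oper of a tuple}
A \emph{Miura operator} is an operator $\pa_x+f+v$ with $v\in\h\otimes K$. To a tuple $\bs y$ we assign
\[
M_{\bs y}=\pa_x+f-\sum_s\frac{\La_s}{x-z_s}+\sum_i\frac{y_i'}{y_i}\,\al_i.
\]
This operator determines $\bs y$. It is gauge equivalent under $H(K)$ to $\pa_x+\sum\ph_if_i$.

\begin{lem}\label{riccati}
Let $\eta\in K^\times$. The gauge transform of $M_{\bs y}$ by $\exp(\eta e_i)$ is a Miura operator if and only if $\eta=F'/F$ with $F'=\ph_i$. In that case it is the operator of the corresponding immediate descendant.
\end{lem}

\begin{proof}
The transform is $M_{\bs y}+\eta\al_i-(\eta'+\eta^2-\eta\,\ph_i'/\ph_i)\,e_i$. The last term vanishes if and only if $F=\ph_i/\eta$ satisfies $F'=\ph_i$.
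\end{proof}

\begin{lem}\label{fertile dormant}
Let $\mc S$ be a set of fertile tuples, each of which has infinitely many immediate descendants in $\mc S$ in every direction. Then $M_{\bs y}$ is dormant for all $\bs y\in\mc S$.
\end{lem}

\begin{proof}
The $p$-curvature of $\pa_x+\sum\ph_if_i$ has only components of negative height. The component of height $-1$ is $\sum(\pa_x^{p-1}\ph_i)f_i$, and it vanishes by fertility.

Suppose that the lemma fails. Choose $\bs y\in\mc S$ for which $\psi=M_{\bs y}^p$ has a non-zero component $\psi_{-j}$ of height $-j$, with $j\ge2$ as small as possible. By (K1), $[e_i,\psi_{-j}]\ne0$ for some $i$. So the component of height $1-j$ of $\on{Ad}(\exp(\eta e_i))\psi$ is a non-zero polynomial in $\eta$. By Lemma \ref{riccati} it is non-zero for some descendant in $\mc S$. This contradicts the choice of $j$.
\end{proof}

\begin{lem}\label{flag}
Let $L$ be a dormant oper over $K$. The tuples $\bs y$ with $M_{\bs y}\cong L$ are fertile, form one equivalence class, and are in bijection with $(G/B_-)(C)$.
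\end{lem}

\begin{proof}
The bundle descends to a $G$-torsor over $C$. This torsor is trivial by the theorems of Tsen and Steinberg \cite[8.6]{BS}. So the horizontal reductions to $B_-$ are the points of $(G/B_-)(C)$.

Each of them is opposite to $E_B$. Indeed, in a trivialization adapted to both reductions the connection form lies in $w\bb_-w^{-1}$ for some $w\in\W$. It involves every $f_i$, so $w=1$. Therefore horizontal reductions correspond bijectively to Miura forms $\pa_x+f+v$ of $L$. The connection $\pa_x+v$ is dormant, so the coordinates of $v$ in the basis $\al_i$ are logarithmic derivatives. Hence each Miura form is $M_{\bs y}$ for a unique tuple.

In the adapted trivialization, the line of type $i$ through the given flag consists of the flags $\exp(\eta e_i)B_-$ and one flag not opposite to $B$. By Lemma \ref{riccati}, the other horizontal flags on this line correspond to the immediate descendants in the direction $i$. Such flags exist, and any two points of $(G/B_-)(C)$ are joined by a chain of such lines.
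\end{proof}

\subsection{Populations as dormant opers}
Let $n\ge2$ and $\La_s\in\A$, and let $X$ be $\PP^1$ with marked points $z_1,\dots,z_n,\infty$.

\begin{theorem}\label{bijection}
The map $\bs y\mapsto M_{\bs y}$ identifies the set of populations with the set of points of
\[
\bigsqcup_{\La_\infty}\ \D(X;\La_1,\dots,\La_n,\La_\infty^*),\qquad \La_\infty\in\A,\quad \sum\La_s-\La_\infty\in Q.
\]
For a population in the part labeled by $\La_\infty$, all weights at infinity lie in $\W_p\cdot\La_\infty$.
\end{theorem}

\begin{proof}
By Lemmas \ref{riccati}--\ref{flag}, a population is the set of all tuples of one dormant oper $L$ over $K$. We show that $L$ extends to $X$. Let $\bs y$ represent a critical point in the population. The operator $M_{\bs y}$ is regular outside the $z_s$ and the roots of the $y_i$, and it defines an oper of weight $\La_s$ at $z_s$. Let $t$ be a root of $y_i$. After subtracting an element of $C$, an antiderivative of $\ph_i$ has a simple pole at $t$. The corresponding descendant has no zero or pole at $t$, so $L$ is regular at $t$.

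For any tuple with weight at infinity $\La$, the gauge transformation $x^\rho$ takes $xM_{\bs y}$ to $x\pa_x+f-\La-\rho+O(1/x)$. So $L$ extends to $\infty$, with residue of class $[\La+\rho]$. By Corollary \ref{decomp} and Lemma \ref{alcove}, $\La\in\W_p\cdot\La_\infty$ for a unique $\La_\infty$ as in the statement, and $L$ has weight $\La_\infty^*$ at $\infty$.

Conversely, let $L$ be a dormant oper on $X$ with weights $\La_s$ at $z_s$. We must find a critical point among its tuples. By Lemma \ref{removable}, over the affine line $L$ comes from a connection without poles, locally of the form $\pa_x+\sum T_if_i+v$. The bundle descends by Cartier's theorem, and $G$-bundles on the affine line are trivial. So the reduction to $B$ becomes a morphism $\sigma:\mathbb A^1\to G/B$.

Take a general constant flag in $(G/B_-)(k)$. It is opposite to every $\sigma(z_s)$. By a dimension count, its relative position with each $\sigma(t)$ has codimension at most one. Represent its tuple $\bs y$ by polynomials whose roots have multiplicities less than $p$.

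If the flag is opposite to $\sigma(t)$, then all $y_j'/y_j$ are regular at $t$, so no $y_j$ vanishes at $t$. Otherwise $t$ is not one of the $z_s$, and for some $i$ the line of type $i$ through our flag contains a constant flag opposite to $\sigma(t)$. Then $\bs y$ is obtained from a tuple without zeros at $t$ by multiplying the $i$-th entry by $F$, where $F'$ is invertible at $t$. The order of $F$ at $t$ is either $1$ or divisible by $p$.

So the roots of the $y_j$ are simple, distinct, and different from the $z_s$. Since $\bs y$ is fertile, the $\ph_i$ have no residues, and $\bs y$ represents a critical point.
\end{proof}

\begin{prop}\label{small}
A critical point with weight at infinity in $\W\cdot\A$ belongs to a population.
\end{prop}

\begin{proof}
Let $\mc S$ be the set of tuples of such critical points. By Lemmas \ref{fertile dormant} and \ref{flag}, it is enough to check the assumption of Lemma \ref{fertile dormant}. We argue as in \cite{MV1}.

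Let $\bs y\in\mc S$ have weight at infinity $\La$. The function $\ph_i$ has no residues and has degree $\ga_i(\La)\le p-2$. Integrating its partial fraction expansion term by term, we get $F$ with $F'=\ph_i$. For all but finitely many $c\in k$, the roots of the polynomial $(F+c)y_i$ avoid the $z_s$ and the roots of all $y_j$. They are then simple, since $F'$ does not vanish at them.

The new function $\ph_i$ is a derivative, so it has no residues. For $j\ne i$ the function $\ph_j$ is multiplied by $(F+c)^{-\ga_j(\al_i)}$. If the exponent is non-zero, then $F'$ vanishes at the roots of $y_j$, so the residues remain zero. The new weight at infinity is $\La$ or $s_i\cdot\La$ for almost all $c$. Hence almost all of these descendants lie in $\mc S$.
\end{proof}

\section{Families of dormant opers}\label{sec fam}

\subsection{Finiteness}

\begin{lem}\label{extension}
Let $X$ be a pointed stable curve over a discrete valuation ring containing $k$, and let an oper be given on the generic fiber. Suppose that the characteristic polynomial of its $p$-curvature is regular at the generic points of the special fiber. Then the oper extends to $X$.
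\end{lem}

\begin{proof}
Consider a local canonical form $\pa+f+\sum v_iV_i$. The special fiber is reduced. So if some $v_i$ is not regular, it has a pole at a generic point of the special fiber. After adjoining a root of the uniformizer, we can choose $\epsilon$ in the maximal ideal of the base so that all $\epsilon^{d_i}v_i$ are regular at this point and one of them is invertible.

The gauge transformation $\epsilon^\rho$ takes $\epsilon\nabla_\pa$ to $\epsilon\pa+M$, where $M=f+\sum\epsilon^{d_i}v_iV_i$. The reduction $\bar M$ of $M$ is not nilpotent, by (K2). The same transformation takes $\epsilon^p\psi(\pa)$ to a regular element with reduction $\bar M^p$. But the assumption implies that this reduction is nilpotent, a contradiction.
\end{proof}

\subsection{Flatness}

\begin{theorem}\label{flat}
For $S$ of finite type over $k$, the morphism $\D(X/S)\to S$ is finite and flat.
\end{theorem}

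\begin{proof}
The morphism is affine, and it is proper by Lemma \ref{extension}. So it is finite.

Fix a closed point of $\D(X/S)$, that is, a dormant oper on a fiber $X_s$. Let $\bb_E\subset\mc F\subset\g_E$ be the bundles on $X_s$ associated with $\bb\subset\bb+\gt_{-1}\subset\gt$. Set
\[
\K=\ker(\nabla:\g_E\to\g_E\otimes\om),\qquad
\K_B=\ker\big(\nabla:\g_E/\bb_E\to(\g_E/\mc F)\otimes\om\big).
\]
These are coherent sheaves on the Frobenius twist of $X_s$. By (K1), the second map is surjective and $\K\cap\bb_E=0$. Set $\mc T=\K_B/\K$.

Consider a small extension of local Artin algebras over $\widehat{\mc O}_{S,s}$ with kernel $I$, and a dormant deformation of our oper over the quotient. We claim that its dormant lifts form a torsor under $\mc T\otimes I$ in the \'etale topology of $X_s$.

Locally choose $\pa$ with $\pa^p=\pa$ and any lift $D$ of $\nabla_\pa$. The element $\Psi=D^p-D\in\g_E\otimes I$ commutes with $D$, and $\Psi^p=0$. So $D+\Psi$ is dormant. By the surjectivity above, a gauge transformation congruent to $1$ modulo $I$ makes it an oper. Thus local lifts exist. Let $D$ be one of them. Any other oper lifting the given one is $D+m$ with $m\in\mc F\otimes I$. By \eqref{jacobson}, it is dormant if and only if $m=\nabla_\pa\xi$ for some $\xi\in\g_E\otimes I$. It is isomorphic to $D$ if and only if $\xi\in(\bb_E+\K)\otimes I$. This proves the claim.

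Next we show that $\chi(\mc T)=0$. The line bundle of a root of height $j$ is $\om^j$, and $\deg\om=2g-2+n$. Therefore
\[
\chi(\K_B)=r(1-g)-N\deg\om=(1-g)\dim G-nN.
\]
Let $X_s$ have $\delta$ nodes, and let $\widetilde\K$ be the sheaf of horizontal sections of $\g_E$ on the normalization. By Lemma \ref{normal}, at a marked point or a node the connection is formally $\pa-\la$ with $\la$ regular. On a branch with coordinate $u$, the sheaf $\widetilde\K$ is generated by $\h$ and the sections $u^{j_\ga}e_\ga$, where $0<j_\ga<p$ and $j_\ga+j_{-\ga}=p$. So the Frobenius pullback of $\widetilde\K$ has colength $pN$ in $\g_E$ at each of the $n+2\delta$ special points, and equals $\g_E$ elsewhere. Hence $\deg\widetilde\K=-(n+2\delta)N$. The same local form shows that $\K$ has colength $r$ in $\widetilde\K$ at each node. Thus
\[
\chi(\K)=(1-g+\delta)\dim G-(n+2\delta)N-\delta r=(1-g)\dim G-nN.
\]

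So the tangent space $H^0(\mc T)$ and the obstruction space $H^1(\mc T)$ have the same dimension $d$. By the standard argument \cite[Section I.2]{Ko}, the complete local ring of $\D(X/S)$ is a quotient of a power series ring in $d$ variables over $\widehat{\mc O}_{S,s}$ by $d$ equations. The fiber is finite, so the equations form a regular sequence on the fiber. This implies flatness.
\end{proof}

The moduli stack of pointed stable curves is connected. Together with Corollary \ref{decomp} this gives the following.

\begin{cor}\label{constant}
The length of $\D(X;\La_1,\dots,\La_n)$ depends only on the genus and the weights.
\end{cor}

\subsection{Nodes}
Let $\widetilde X$ be obtained from $X$ by separating the branches at one node and marking the two new points. It may be disconnected.

\begin{lem}\label{node}
We have
\[
\D(X;\La_1,\dots,\La_n)=\bigsqcup_{\La\in\A\cap Q}\D(\widetilde X;\La_1,\dots,\La_n,\La,\La^*).
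\]
\end{lem}

\begin{proof}
Near the node take a generator $\pa$ of $\om^{-1}$ with leading terms $u\pa_u$ and $-v\pa_v$ on the two branches. A family of opers on $X$ is a family on $\widetilde X$ whose canonical forms with respect to $\pa$ agree at the two new points. By (K2) this means that the residues $M',M''$ satisfy $[M']=[-M'']$. Dormancy can be checked away from the node. Now apply Corollary \ref{decomp}.
\end{proof}

\section{Connections with two poles and the affine Weyl group}\label{sec two}

In this section we fix $\la,\mu\in\A+\rho$ and set $q=x^p$.

\subsection{Bundles with two flags}\label{bundles}
The \emph{type} of a $G$-bundle on $\PP^1$ is its class in $\pi_1(G)=P/Q$. If the bundle has a reduction to $B$ whose root line bundles have degrees $\ga(\beta)$, then its type is $\beta$.

Consider $G$-bundles on the $q$-line $\PP^1$ with a reduction to $B$ at $0$ and a reduction to $B_-$ at $\infty$. We recall some standard facts about them, see \cite{Fa}, \cite[Section 1]{HNY}. They form a smooth algebraic stack of dimension $-r$. For $w\in\W$ and $\beta\in P$, take the trivial bundle over $q\ne0,\infty$, and extend it by the standard frame at $0$ and by the frame $q^{-\beta}\dot w$ at $\infty$. We denote the result by $\E_\ka$, where $\ka=w\mu+p\beta$. By the Birkhoff decomposition, every geometric point of the stack is isomorphic to exactly one $\E_\ka$, and a quasi-compact open substack contains finitely many of them.

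The group $\on{Aut}\E_\ka$ is smooth, connected and solvable, with maximal torus $H$ and Lie algebra $\h\oplus\n_\ka$, where
\begin{equation}\label{aut}
\n_\ka=\on{span}\{\,q^je_\ga\ |\ \ga(\la)+pj>0>\ga(\ka)+pj\,\}.
\end{equation}
So $\dim\n_\ka$ is the number of walls separating $\ka$ from the fundamental alcove.

Let $\B$ be the open and closed substack of bundles of type zero. Its points are the $\E_\ka$ with $\ka\in\W_p\mu$. For $\ka=w\mu$, $w\in\W_p$, set $\epsilon(\ka)=\det(w)$. The point $\E_\mu$ is open and dense in $\B$, being the only one with automorphism group of dimension $r$.

Let $\N$ be the stack of pairs $(\E,\theta)$, where $\E\in\B$ and $\theta$ is a global section of the sheaf $\mathfrak a$ of infinitesimal automorphisms of $\E$ preserving both reductions. The images of $\theta(0)$ and $\theta(\infty)$ in $\h$ define morphisms $a,b:\N\to\h$.

The part of $\N$ over $\E_\ka$ is the quotient stack $(\h\oplus\n_\ka)/\on{Aut}\E_\ka$. It is irreducible of dimension $0$. Let $\N_\ka$ be its reduced closure, and let $Z_\ka$ be the reduced closure of $\n_\ka/\on{Aut}\E_\ka$. Thus:
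\begin{enumerate}
\item[$\bullet$] $\N$ has pure dimension $0$, and its irreducible components are the $\N_\ka$;
\item[$\bullet$] the locus $a=0$ has pure dimension $-r$, and its components are the $Z_\ka$;
\item[$\bullet$] $Z_\mu$ is the smooth substack $\B$, given by the equation $\theta=0$;
\item[$\bullet$] if $\ka\in w\mu+pQ$ with $w\in\W$, then $b=w^{-1}a$ on $\N_\ka$.
\end{enumerate}

\begin{lem}\label{smooth}
The stack $\N$ is smooth at every point where no root vanishes on $a$.
\end{lem}

\begin{proof}
Along a small extension with kernel $I$ we can lift $\E$. The obstruction to lifting $\theta$ lies in $H^1(\mathfrak a)\otimes I$. Changing the lift of $\E$ by $\xi\in H^1(\mathfrak a)\otimes I$ changes the obstruction by $\pm[\theta,\xi]$. For $\E_\ka$, the summand of $\mathfrak a$ of $H$-weight zero is $\h\otimes\mc O$, which has no $H^1$. So the eigenvalues of $\on{ad}\theta$ on $H^1(\mathfrak a)$ have the form $\ga(a)$. They are non-zero, so the obstruction can be removed.
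\end{proof}

\subsection{The alternating sum}
Let $c(\ka,\ka')$ be the Samuel multiplicity along $Z_{\ka'}$ of the ideal generated on $\N_\ka$ by the $r$ coordinates of $a$. It is zero if $Z_{\ka'}\not\subset\N_\ka$. It can be computed in any smooth chart, at any generic point of the preimage of $Z_{\ka'}$. Indeed, multiplicities are preserved by a flat local homomorphism whose closed fiber is a field. For fixed $\ka'$, only finitely many $c(\ka,\ka')$ are non-zero.

\begin{theorem}\label{alternating}
We have $\sum_\ka\epsilon(\ka)\,c(\ka,\ka')=1$ if $\ka'=\mu$. For $\ka'\ne\mu$ this sum is zero.
\end{theorem}

\begin{proof}
Over the open point $\E_\mu$ the stack $\N$ is $\h/H$, with trivial action. So $c(\mu,\mu)=1$, and $c(\ka,\mu)=0$ for $\ka\ne\mu$.

Let $\ka'\ne\mu$. Then $\ga_i(\ka')<0$ for some $i\in\{0,\dots,r\}$. Replacing the Iwahori subgroup at $q=0$ by the $i$-th minimal parahoric subgroup gives a $\PP^1$-bundle $\B\to\B_i$. For $(\E,\theta)\in\N$, the element $\theta$ induces a vector field on the fiber through $\E$, and this field vanishes at $\E$. Let $\N^{(i)}\subset\N$ be the open substack where the field is not identically zero. There its zeros form a relative divisor $\E+\E'$ of degree two, and $\theta$ is also an infinitesimal automorphism of $\E'$. We obtain an involution
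\[
\sigma_i:\N^{(i)}\to\N^{(i)},\qquad(\E,\theta)\mapsto(\E',\theta).
\]

A general point of $\N_\ka$ is isomorphic to $(\E_\ka,\theta)$ with $\theta\in\h$ general. The two zeros are then the two $H$-fixed points of the fiber. So $\sigma_i$ changes the frame at $0$ by $\dot s_i\in G(k[q,q^{-1}])$. It follows that $\sigma_i$ exchanges $\N_\ka$ and $\N_{s_i\ka}$. On these reduced stacks it transforms $a$ by the linear part of $s_i$, so it preserves the ideal generated by $a$.

By \eqref{aut}, $\n_{\ka'}$ contains the root vector of the simple affine root $\ga_i$. Hence a general element of $\n_{\ka'}$ induces a non-zero vector field with a double zero. So the generic point of $Z_{\ka'}$ lies in $\N^{(i)}$ and is fixed by $\sigma_i$. Therefore $c(\ka,\ka')=c(s_i\ka,\ka')$, and the terms of the sum cancel in pairs.
\end{proof}

\subsection{From connections to pairs}
A \emph{connection with two poles} is a $G$-bundle $E$ on the $x$-line $\PP^1$ with a connection having logarithmic poles at $0$ and $\infty$. We identify it with the everywhere regular operator $D=\nabla_{x\pa_x}$, whose values $D(0),D(\infty)$ lie in the fibers of $\g_E$. The next lemma is an elementary case of the correspondence between connections and Higgs fields in characteristic $p$, cf. \cite{OV}.

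\begin{lem}\label{jordan}
Let $A$ be a local Artin $k$-algebra with residue field $k$. The following groupoids are equivalent, functorially in $A$:
\begin{enumerate}
\item[1.] connections with two poles over $A$ whose reduction to $k$ has type $\la-\mu$ and satisfies $[-D(0)]=[\la]$, $[-D(\infty)]=[\mu]$;
\item[2.] $A$-points of $\N$ whose reduction to $k$ satisfies $a=0$.
\end{enumerate}
Under this equivalence $[-D(0)]=[\la-a]$ and $[-D(\infty)]=[\mu-b]$. The connection is dormant if and only if $\theta=0$.
\end{lem}

\begin{proof}
Let $D$ be as in part 1. The global section $\Psi=D^p-D$ of $\g_E$ has constant characteristic polynomial, and modulo the maximal ideal of $A$ it vanishes at $x=0$. So $\Psi$ is nilpotent. For large $j$ the operator
\[
D_0=D^{p^j}=D+\Psi+\Psi^p+\cdots
\]
is a dormant connection, and $\theta=D-D_0$ is a nilpotent section horizontal for $D_0$. Conversely, any such pair $(D_0,\theta)$ is recovered in this way from $D=D_0+\theta$. Clearly $D$ is dormant if and only if $\theta=0$.

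It remains to identify the dormant connections $D_0$ with bundles with two flags. Over $x\ne0,\infty$ we use Cartier descent. Over $A[[x]]$, Lemma \ref{normal} gives a frame in which
\[
D_0=x\pa_x-\la=x^\la\,(x\pa_x)\,x^{-\la}.
\]
The automorphisms of this connection are the elements of $G(A[[x]])$ of the form $x^\la\phi\,x^{-\la}$ with $\phi\in G(A((q)))$. At the closed point such an element centralizes $\la$, so its value lies in $H$ by Lemma \ref{alcove}. It therefore lies in the big cell, and regularity can be tested on each root coordinate separately. Since $0<\ga(\la)<p$ for $\ga>0$, the condition is that $\phi$ lies in the Iwahori subgroup of $G(A[[q]])$ defined by $B$. At $\infty$ we use the form $x\pa_x-\mu$ and get the Iwahori subgroup defined by $B_-$.

Formal gluing now gives the equivalence. Horizontal sections of $\g_E$ become sections of $\mathfrak a$, and in the frames above they take the values $a$ at $0$ and $b$ at $\infty$. Such a section is nilpotent if and only if $a$ vanishes over $k$.

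Finally, $\E_\ka$ corresponds to a bundle $E$ with root line bundles of degrees $\ga(\la-\ka)$. For $\ka=w\mu+p\beta$, the type of $E$ is $\la-\mu$ if and only if $\beta\in Q$.
\end{proof}

\section{The case of three points}\label{sec three}

In this section $X$ is $\PP^1$ with marked points $0,1,\infty$. We fix $\La\in\A$.

\subsection{Opers with free residues}
Let $Y\subset\Op(X)$ be the closed subscheme of opers which are $\La$-regular at $1$. There is no condition at $0$ and $\infty$. By Lemma \ref{removable}, $Y$ parametrizes connections $(E,D)$ with two poles, together with a reduction $E_B$ such that locally
\begin{equation}\label{Y}
D=x\pa_x+\sum_i\phi_if_i+v,\qquad v\in\bb\otimes\mc O,
\end{equation}
where $\phi_i$ is a local equation of the point $1$ taken with multiplicity $\ga_i(\La)$. The line bundle of a root $\ga$ has degree $-\ga(\La)$, so $E$ has type $-\La$.

\begin{lem}\label{finite}
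The morphism $[-D(0)]:Y\to\h/\W$ is finite. If $[-D(0)]=[\tau]$ at a geometric point, with $\tau\in\h$, then $[-D(\infty)]=[\tau+\beta]$ for some $\beta\in P/pP$.
\end{lem}

\begin{proof}
The section $\Psi=D^p-D$ of $\g_E$ is regular on $\PP^1$, so its class is constant. It equals $[D(0)^p-D(0)]$, which is a regular function of $[D(0)]$. By Lemma \ref{extension} the morphism is proper. It is affine, hence finite.

Let $[-D(\infty)]=[\tau']$. Comparing $\Psi(0)$ and $\Psi(\infty)$, we can choose $\tau'$ in its $\W$-orbit so that $\tau'^{\,p}-\tau'=\tau^p-\tau$. Then $\tau'-\tau\in P/pP$.
\end{proof}

Let $\tau$ be the generic point of $\h$. The fiber $Y_\tau$ is a finite scheme over $k(\h)$. The classes $[\tau+\beta]$, $\beta\in P/pP$, are distinct. Let $m(\beta)$ be the degree over $k(\h)$ of the part of $Y_\tau$ supported where $[-D(\infty)]=[\tau+\beta]$. The group $\W$ acts on $Y_\tau$ through its action on $k(\h)$ and permutes these parts. Hence
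\begin{equation}\label{invariant}
m(w\beta)=m(\beta),\qquad w\in\W.
\end{equation}
Note that the function $m$ depends only on $\La$.

\subsection{Specialization of the residues}
Let $\La_0,\La_\infty\in\A$ satisfy $\La_0+\La-\La_\infty\in Q$. Set $\la=\La_0+\rho$ and $\mu=\La_\infty+\rho$.

\begin{theorem}\label{racah}
We have
\[
\len\D(X;\La_0,\La,\La_\infty^*)=\sum_{w\in\W}\det(w)\,m(w\mu-\la).
\]
\end{theorem}

Let $\Sigma\subset Y(k)$ be the finite set of points with $[-D(0)]=[\la]$ and $[-D(\infty)]=[\mu]$. For $o\in\Sigma$ let $A_o$ be the complete local ring of $Y$ at $o$. Lemma \ref{jordan} gives a morphism from its formal spectrum to $\N$. By Lemma \ref{removable}, the scheme in the theorem is a subscheme of $Y$ supported in $\Sigma$. By Lemma \ref{jordan}, its local ring at $o$ is the quotient of $A_o$ by the equation $\theta=0$.

\begin{lem}\label{presentation}
There is a smooth chart of $\N$ with a complete local ring $R$ of dimension $d+r$, such that $A_o=R/(\xi_1,\dots,\xi_d)$, compatibly with the morphisms to $\N$.
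\end{lem}

\begin{proof}
Take any smooth chart through the image of $o$, of relative dimension $e$. Its complete local ring $R_0$ has dimension $e$. By Lemma \ref{jordan} it carries a formal family of connections deforming $(E,D)$.

The bundle $\g_E/\bb_E$ is filtered by line bundles of non-negative degrees, so it has no $H^1$. Hence the deformations of $E_B$ in this family are parametrized by a power series ring $R$ over $R_0$ in $e'=h^0(\g_E/\bb_E)$ variables. This is a complete local ring of the product of the chart with an affine space.

Let $\mc G\subset\g_E/\bb_E$ be the sum of the line bundles of the roots $-\ga_i$, the $i$-th one twisted down $\ga_i(\La)$ times at the point $1$. Condition \eqref{Y} on a deformation says that the section of $\g_E/\bb_E$ defined by $D$ lies in $\mc G$. The quotient of $\g_E/\bb_E$ by $\mc G$ is flat over the base. At the closed point $\mc G\cong\mc O^r$, so this quotient has $h^1=0$ and $h^0=e'-r$. Thus \eqref{Y} imposes $e'-r$ equations.

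The resulting ring classifies deformations of $o$ together with a lift to the first chart. So it is a power series ring in $e$ variables over $A_o$. Setting these variables to zero, we obtain $A_o$ from $R$ by $e'-r+e=\dim R-r$ equations.
\end{proof}

We use Lech's associativity formula \cite{Le}. If $R$ is an equidimensional complete local ring and $(\bs a,\bs\xi)$ is a system of parameters divided into two groups, then the Samuel multiplicities satisfy
\begin{equation}\label{lech}
e(\bs a,\bs\xi;R)=\sum_\pp e(\bs a;R_\pp)\,e(\bs\xi;R/\pp),
\end{equation}
where $\pp$ runs over the minimal primes of the ideal $(\bs a)$.

\begin{proof}[Proof of Theorem \ref{racah}]
Fix $o\in\Sigma$, and take $R$ and $\bs\xi$ from Lemma \ref{presentation}. Let $\bs a$ be the coordinates of $a$. The map $\h\to\h/\W$ is \'etale at $\la$. So $A_o$ is finite over $k[[\bs a]]$ by Lemma \ref{finite}, and $(\bs a,\bs\xi)$ is a system of parameters of $R$.

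The morphism $\on{Spec}R\to\N$ is flat with geometrically regular fibers. Pullback along it preserves reducedness, regularity, codimensions, and the multiplicities $c(\ka,\ka')$. Let $R_\ka$ and $\bar R_\ka$ be the quotients of $R$ defined by $\N_\ka$ and $Z_\ka$. They are zero or equidimensional, of dimensions $d+r$ and $d$ respectively. We compute
\[
e_\ka(o)=e(\bs a,\bs\xi;R_\ka)
\]
in two ways.

First, \eqref{lech} gives $e_\ka(o)=\sum_{\ka'}c(\ka,\ka')\,e(\bs\xi;\bar R_{\ka'})$. By Theorem \ref{alternating},
\begin{equation}\label{first}
\sum_\ka\epsilon(\ka)\,e_\ka(o)=e(\bs\xi;\bar R_\mu)=\len\big(\bar R_\mu/(\bs\xi)\big).
\end{equation}
The last equality holds because $\bar R_\mu$ is regular or zero. Since $Z_\mu$ is given by $\theta=0$, the right hand side is the length of $\D(X;\La_0,\La,\La_\infty^*)$ at $o$.

Second, apply \eqref{lech} with the two groups exchanged. The minimal primes $\pp$ of $(\bs\xi)$ are the generic points of $\on{Spec}A_o$, and each lies over the generic point of $\on{Spec}k[[\bs a]]$. By Lemma \ref{smooth} the ring $R_\pp$ is regular. So $\pp$ lies on exactly one $\N_\ka$, and $e(\bs\xi;R_\pp)$ is the length of $(A_o)_\pp$. The number $e(\bs a;R/\pp)$ is the rank of $R/\pp$ over $k[[\bs a]]$. Thus $e_\ka(o)$ is the degree of the part of the generic fiber of $A_o$ over $k[[\bs a]]$ which maps to $\N_\ka$.

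Put $\tau=\la-a$. After extension of scalars to the fraction field of $k[[\bs a]]$, the scheme $Y_\tau$ is the union of the generic fibers of the complete local rings of $Y$ at all points over $[\la]$. Let $w\in\W$. A point of $Y_\tau$ with $\beta=w\mu-\la$ specializes to a point of $\Sigma$. On the other hand, on $\N_\ka$ with $\ka\in w\mu+pQ$ we have
\[
[-D(\infty)]=[\mu-w^{-1}a]=[\tau+w\mu-\la].
\]
The elements $w\mu-\la$ of $P/pP$ are distinct by Lemma \ref{alcove}. Therefore
\begin{equation}\label{second}
\sum_{o\in\Sigma}\ \sum_{\ka\in w\mu+pQ}e_\ka(o)=m(w\mu-\la).
\end{equation}
For $\ka\in w\mu+pQ$ we have $\epsilon(\ka)=\det(w)$. The theorem follows by summing \eqref{first} over $\Sigma$ and using \eqref{second}.
\end{proof}

\subsection{The zero weight}

\begin{lem}\label{unit}
Let $\La_\infty\in\A$ and $\La-\La_\infty\in Q$. The scheme $\D(X;0,\La,\La_\infty^*)$ is a reduced point if $\La_\infty=\La$, and is empty otherwise.
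\end{lem}

\begin{proof}
The substitution $x\mapsto1-x$ moves the zero weight to the point $1$. By Lemma \ref{removable} we are then counting dormant opers on $\PP^1$ with marked points $0,\infty$. Here $\om$ is trivial, so every oper is $x\pa_x+f+v$ with a constant $v\in V$. The weights require
\[
[f+v]=[-\La-\rho]=[-\La_\infty-\rho].
\]
By (K2) and Lemma \ref{alcove}, these equations define a reduced point if $\La_\infty=\La$, and the empty scheme otherwise. In the first case $f+v$ is conjugate to $-\La-\rho$, so the oper is dormant.
\end{proof}

\begin{theorem}\label{three}
If $\La_0,\La,\La_\infty\in\A$ and $\La_0+\La-\La_\infty\in Q$, then
\[
\len\D(X;\La_0,\La,\La_\infty^*)=\Ver_0(\La_0,\La,\La_\infty^*).
\]
\end{theorem}

\begin{proof}
We use the alternants $J_\la$ and the scalar product defined in the Appendix. The function $\chi=\sum_\beta m(\beta)e^\beta$ on $\Gamma$ is $\W$-invariant by \eqref{invariant}. So Theorem \ref{racah} says that
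\begin{equation}\label{scalar}
\len\D(X;\La_0,\La,\La_\infty^*)=\langle\chi J_{\La_0+\rho},J_{\La_\infty+\rho}\rangle.
\end{equation}
Take $\La_0=0$ and let $\La_\infty$ vary. Lemmas \ref{unit} and \ref{basis} give $\chi J_\rho=J_{\La+\rho}$. By the Weyl character formula, $\chi=\chi_\La$ on $\Gamma^{\rm reg}$. The alternants vanish outside $\Gamma^{\rm reg}$, so we may replace $\chi$ by $\chi_\La$ in \eqref{scalar} for every $\La_0$. The theorem now follows from \eqref{genus zero}.
\end{proof}

\subsection{Proof of Theorems \ref{th pop} and \ref{th main}}
We start with Theorem \ref{th main}. Finiteness is part of Theorem \ref{flat}. By Lemma \ref{representatives} we may assume that all $\La_s$ lie in $Q$. By Corollary \ref{constant} we may take a curve whose normalization is a union of lines with three special points each. Lemma \ref{node} and Theorem \ref{three} express the length as a sum, over all labelings of the nodes by $\A\cap Q$, of products of numbers $\Ver_0$ with three arguments. By Lemma \ref{gluing} this sum is $\Ver_g(\La_1,\dots,\La_n)$. Theorem \ref{th main} is proved.

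The first two parts of Theorem \ref{th pop} follow from Lemma \ref{flag} and Theorem \ref{bijection}. The third follows from Theorem \ref{bijection}, Theorem \ref{th main} and Lemma \ref{walton}. The fourth is contained in Proposition \ref{small}. Theorem \ref{th pop} is proved.

\section{Appendix: characters at points of order $p$}

For $\la\in P$ and functions $F_1,F_2$ on $\Gamma$, set
\[
J_\la=\sum_{w\in\W}\det(w)\,e^{w\la},\qquad
\langle F_1,F_2\rangle=\frac1{p^r|\W|}\sum_{\zeta\in\Gamma}F_1(\zeta)\overline{F_2(\zeta)}.
\]
We have $\chi_\La J_\rho=J_{\La+\rho}$, $\chi_{\La^*}=\overline{\chi_\La}$, and $|J_\rho|^2=\prod_\al(1-e^\al)$. The group $\W$ acts freely on the regular elements of the torus of a simply connected group. Every other element is fixed by a reflection. Hence anti-invariant functions vanish outside $\Gamma^{\rm reg}$, and
\begin{equation}\label{genus zero}
\Ver_0(\La_1,\dots,\La_n,\La_\infty^*)=\langle\chi_{\La_1}\cdots\chi_{\La_n}J_\rho,\ J_{\La_\infty+\rho}\rangle.
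\end{equation}

\begin{lem}\label{basis}
The functions $J_{\La+\rho}$, where $\La\in\A$ runs over a fixed coset of $Q$, form an orthonormal basis of the anti-invariant functions on $\Gamma$.
\end{lem}

\begin{proof}
The functions $e^\beta$, $\beta\in P/pP$, are the characters of $\Gamma$. If $\beta$ is not regular, it is fixed by a reflection, so $J_\beta=0$. The regular orbits are described by Lemma \ref{alcove}.
\end{proof}

\begin{lem}\label{gluing}
For any lists $\bs\La,\bs\La'$ of weights in $\A$, and with $\La$ running over $\A\cap Q$,
\begin{align*}
\sum_\La\Ver_g(\bs\La,\La,\La^*)&=\Ver_{g+1}(\bs\La),\\
\sum_\La\Ver_g(\bs\La,\La)\Ver_{g'}(\bs\La',\La^*)&=\Ver_{g+g'}(\bs\La,\bs\La').
\end{align*}
\end{lem}

\begin{proof}
By Lemma \ref{basis} the matrix $p^{-r/2}J_{\La+\rho}(\zeta)$, with $\zeta\in\Gamma^{\rm reg}/\W$, is unitary. So $\sum_\La\chi_\La(\zeta)\chi_{\La^*}(\zeta')$ equals $p^r/|J_\rho(\zeta)|^2$ if $\zeta=\zeta'$, and is zero otherwise. Substitute this in \eqref{verlinde}.
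\end{proof}

\begin{lem}\label{representatives}
Let $\La_s\in\A$ have their sum in $Q$. Define $\La_s'\in\A\cap Q$ by $[\La_s'+\rho]=[\La_s+\rho]$. Then $\Ver_g(\La_1,\dots,\La_n)=\Ver_g(\La_1',\dots,\La_n')$.
\end{lem}

\begin{proof}
Write $\La_s'+\rho=w_s(\La_s+\rho)+p\beta_s$ with $w_s\in\W$, $\beta_s\in P$. Then $\chi_{\La_s'}=\det(w_s)\chi_{\La_s}$ on $\Gamma^{\rm reg}$. The elements $(w_s,p\beta_s)$ lie in the stabilizer of the fundamental alcove in $\W\ltimes pP$, which is isomorphic to $P/Q$ by $(w,p\beta)\mapsto\beta$. We have $p\sum\beta_s\in Q$, so $\sum\beta_s\in Q$. Hence the product of these elements is $1$, and $\prod\det(w_s)=1$.
\end{proof}

\begin{lem}\label{walton}
If $\La_\infty\in\A$ and $\sum\La_s-\La_\infty\in Q$, then \eqref{genus zero} equals \eqref{fusion}.
\end{lem}

\begin{proof}
Decompose $\chi_{\La_1}\cdots\chi_{\La_n}$ into irreducible characters $\chi_\La$. Every $\La$ which occurs is congruent to $\La_\infty$ modulo $Q$. By Lemma \ref{basis}, $\langle J_{\La+\rho},J_{\La_\infty+\rho}\rangle$ equals $\det(w)$ if $\La=w\cdot\La_\infty$ with $w\in\W_p$, and is zero otherwise.
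\end{proof}

\end{document}
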